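# The free Fermi gas in high dimensions is not number rigid

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ghosh and Krishnapur asked whether every translation-invariant determinantal process on $\mathbb R^d$ with a projection kernel is number rigid. We show that the answer is no in every dimension. Our main theorem treats the canonical example, the ground state of the free Fermi gas, which for $d=1$ is the sine process. For all sufficiently large $d$, its reduced Palm measures of all orders are equivalent to the process itself. The proof reveals the particles at adaptively chosen rates and controls the conditional kernel on all scales.

## 1. Introduction

Let $f:\mathbb R^d\to[0,1]$ have bounded support and positive integral. Write $\mu_f$ for the determinantal process with kernel
$$(2\pi)^{-d}\int f(k)e^{ik\cdot(x-y)}\,dk .$$
It is stationary and mixing [So]. The kernel is a projection when $f=1_A$, and we then write $\mu_A$. If $A$ is a ball, $\mu_A$ is the *free Fermi gas*, or Fermi-sphere process [TSZ]. The reduced Palm measures $\mu^{x_1,\dots,x_k}$ are determinantal, with Schur complements as kernels [ST].

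A process is *number rigid* if the configuration outside any bounded set determines the number of points inside it. We call $\mu_A$ *fully tolerant* if $\mu_A^{x_1,\dots,x_k}$ is equivalent to $\mu_A$ for every $k$ and almost every $(x_1,\dots,x_k)$.

The correlation functions of $\mu_A$ are positive almost everywhere. By Campbell's formula, full tolerance therefore implies that the conditional law in a bounded set, given the outside, is almost surely equivalent to the Poisson law. In particular the outside determines neither the number of points nor any other nonconstant statistic.

### Previous results

- The sine, Ginibre, Airy and Bessel processes are number rigid [G1, GP, B]. So is $\mu_A$ in $d=1$ when $A$ is a finite union of intervals [BDQ] or a suitable Cantor set [LQW].
- Rigidity forces Palm measures of different orders to be singular [OS, G2].
- A rigid determinantal process with Hermitian kernel must have a projection kernel [GK]. The converse fails for Bergman kernels on bounded domains [HS, BFQ]. Ghosh and Krishnapur [GK, §2.2] asked whether it holds for translation-invariant processes on $\mathbb R^d$.
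- Negative results in this class concern only prediction by *linear* statistics [BDQ, L]. This does not decide the question: small Gaussian perturbations of $\mathbb Z^3$ are rigid [PS], although linear prediction fails for them.
- In physics, the fidelity $\int\sqrt{d\mu^0\,d\mu^x}$ of a Fermi gas is predicted to stay positive as $|x|\to\infty$ when $d\ge2$. This is called strong-to-weak symmetry breaking [Sa], and it has experimental support [W]. The rigorous lower bound in [Sa], for lattice fermions, decays like $|x|^{-(d+1)/2}$.

### New results

**Theorem 1.** *There is $d_0$ such that the free Fermi gas is fully tolerant in every dimension $d\ge d_0$. Moreover $\|\mu^0-\mu\|_{TV}\le Ce^{-c_0\sqrt d}$ for absolute constants $C,c_0>0$.*

**Theorem 2.** *For every $d\ge1$ there is a compact set $A\subset\mathbb R^d$ of positive measure such that $\mu_A$ is fully tolerant.*

**Theorem 3.** *For every bounded $A$ of positive measure, either $\mu_A^0\perp\mu_A$ or $\mu_A$ is fully tolerant.*

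By mixing, Theorem 1 gives
$$\lim_{|x|\to\infty}\int\sqrt{d\mu^0\,d\mu^x}=\Big(\int\sqrt{d\mu^0\,d\mu}\Big)^2>0 .$$
This proves the predicted symmetry breaking for the infinite-volume continuum gas in high dimensions. The value of $d_0$ given by the proof is very large. The Fermi ball in dimensions $2\le d<d_0$ remains open.

### The method

As particles are revealed, the likelihood ratio between $\mu^0$ and $\mu$ evolves as a martingale. It barely moves as long as each hidden particle is weakly correlated with many others. Revealing particles uses up this property, so it must be renewed on larger and larger scales. A rank inequality forces a small amount of long-range correlation at each new scale, and the revelation process amplifies it.

The process is an adaptive version of the sampling algorithm of [HKPV], in the spirit of stochastic localization [E]. The martingale property of conditional kernels appears in [BQS]. The guiding heuristic is Levitov's picture of delocalization by long-range hopping [Le].

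Below, $C$ denotes absolute constants, independent of the parameters $\kappa,d,j$ introduced later. The letter $c_0$ denotes small positive absolute constants.

## 2. Revealing the particles

Let $A=-A$ be a ball or a finite union of cubes. Put
$$\mathbb T=\mathbb R^d/L\mathbb Z^d,\qquad \Lambda=A\cap(2\pi/L)\mathbb Z^d,\qquad n=|\Lambda|,\qquad e_k(x)=e^{ik\cdot x}.$$
Normalize $dx$ on $\mathbb T$ to have mass $n$. Let $X$ be the determinantal process of the projection onto $\mathcal H=\operatorname{span}\{e_k:k\in\Lambda\}$. Its density is a squared Slater determinant $|\Psi|^2$. Its kernel is real and equals $1$ on the diagonal.

Locally uniform convergence of bounded kernels implies convergence in total variation on bounded sets, by inclusion–exclusion and Hadamard's inequality. Thus $X$ and its Palm measures converge in this sense as $L\to\infty$. We always fix a finite time horizon first and then take $L$ large.

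Reveal a hidden particle at $x$ at a rate $r_t(x)\in[0,2]$ that depends on the past. Set $\omega_t(x)=\exp(-\int_0^t r_{t'}(x)\,dt')$. Let $V_t\subset\mathcal H$ consist of the functions vanishing at all revealed points, and let $\Gamma_t$ be its reproducing kernel in $L^2(\omega_t\,dx)$.

By Bayes' formula, the hidden set has density proportional to $|\Psi|^2\prod\omega_t(x)$. It is therefore determinantal with kernel $\Gamma_t$ with respect to $\omega_t\,dx$. Suppressing $t$, define
$$\lambda_x=\Gamma(x,x),\qquad \pi(dx)=\omega_x\lambda_x\,dx,\qquad c(x,y)=\frac{\Gamma(x,y)}{\sqrt{\lambda_x\lambda_y}},$$
$$M(x,y)=c(x,y)^2,\qquad \nu_x(dy)=M(x,y)\,\pi(dy).$$
We have $\lambda\le e^{2t}$. The same Bayes computation shows that $\lambda_x$ is the likelihood ratio of the history under $\mu^x$ relative to $\mu$.

A particle is revealed in $dz$ at rate $r_z\pi(dz)$. At such a jump, and between jumps, respectively,
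$$\Gamma\mapsto\Gamma-v_z,\qquad \dot\Gamma=\int v_z\,r_z\pi(dz),\qquad\text{where } v_z(x,y)=\frac{\Gamma(x,z)\Gamma(z,y)}{\lambda_z}.\tag{1}$$
Hence $\Gamma$ is a martingale.

The kernel $c$ is an orthogonal projection on $L^2(\pi)$. So each $\nu_x$ is a probability measure, and $Mf(x)=\int f\,d\nu_x$ is a Markov operator reversible for $\pi$. For three points $x,y,z$ we always write
$$a=c(x,z),\qquad b=c(y,z),\qquad c=c(x,y).$$

A *field* is a function of the location and the current state. For a field $f$ put
$$\langle f\rangle=\frac1n\,\mathbb E\int f\,d\pi,\qquad [f]=e^t\langle f\rangle .$$
When $r=1+\rho$ with $0\le\rho\le1$, we have $[1]\le1$. The *mass* of a set $S$ is $[1_S]$. An *edge* is a pair $(x,y)$. Edges are measured by $[\int\cdot\,d\nu_x]$, which is symmetric in the two endpoints.

Let $f^z$ be the value of $f$ after a jump at $z$, and choose any lower values $\check f^z\le f^z$. Define
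$$\mathcal Df=\dot f+\int(1-a^2)(\check f^z-f)\,r_z\pi(dz),$$
where $\dot f$ is the derivative between jumps. Write $\operatorname{Rem}_F(f',f)=F(f')-F(f)-F'(f)(f'-f)$. A jump multiplies $\lambda_x$ by $1-a^2$. So for decreasing $F$, (1) gives
$$\frac d{dt}[F(f)]\le\Big[-\rho F(f)+F'(f)\,\mathcal Df+\int(1-a^2)\operatorname{Rem}_F(\check f^z,f)\,r_z\pi(dz)\Big].\tag{2}$$
If $F$ depends on $t$, the term $\partial_tF$ is added.

## 3. Sharp and flat edges

Since $\lambda$ can drop abruptly, we normalize $\Gamma$ by an increasing auxiliary field $N$. Put $\alpha_{xz}=\Gamma(x,z)/\lambda_z$, start from $N=1$, and let
$$N_x\mapsto N_x+\alpha_{xz}^2N_z\ \text{ at a jump at }z,\qquad \dot N_x=C_1\int\alpha_{xz}^2N_z\,r_z\pi(dz).$$
Here $C_1$ is a large absolute constant. Put $w=N/\lambda$. Since $\int\alpha_{xz}^2\omega_x\,dx=1/\lambda_z$,
$$\langle w\rangle\le e^{Ct},\qquad w\ge e^{-2t}.\tag{3}$$

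Fix a small $\kappa>0$. For a threshold $T\ge0$ define
$$m_{xy}=\frac{\Gamma(x,y)^2}{N_xN_y}=\frac{M(x,y)}{w_xw_y},\qquad \theta(m)=\frac1{1+m^\kappa e^{T-t}},\qquad \chi=1-\theta .$$
Write $\chi_{xy}=\chi(m_{xy})$, and similarly for $\theta$. The *sharp fraction* and *flat fraction* at $x$ are
$$\sigma(x)=\int\chi_{xy}\,\nu_x(dy),\qquad \tau(x)=1-\sigma(x).$$
Note that $\partial_t\theta=\chi\theta$.

**Lemma 1.** *Let $\Delta$ be the jump of $\Gamma(x,y)^2\chi_{xy}$ at $z$, plus the contributions of $z$ to its derivative through $\dot\Gamma$ and $\dot N$, per unit of $r_z\pi(dz)$. Then, with $m_*=\min(m_{xz},m_{zy})$,*
$$\Delta\le v_z(x,y)^2\,(\chi+C\kappa\chi\theta)(m_*).$$

*Proof.* Divide $\Gamma(x,y)$ and $v_z(x,y)$ by $\sqrt{N_xN_y}$ and call the results $\gamma$ and $v$. Let $S$ be the larger of the relative jumps of $N_x$ and $N_y$. Then $v^2=Sm_*$.

Put $k(m)=m\chi'(m)=\kappa\chi\theta$, so that $|mk'|\le\kappa k$. Put $G_S(\gamma)=\gamma^2\chi(\gamma^2/(1+S))$. Since $\chi$ is increasing,
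$$\frac{\Delta}{N_xN_y}\le\big\{G_S(\gamma-v)-G_S(\gamma)+vG_S'(\gamma)\big\}+v\big\{G_0'(\gamma)-G_S'(\gamma)\big\}-C_1S\gamma^2k(\gamma^2).$$
We have $G_S'=2\gamma(\chi+k)$ and $G_S''\le2(\chi+4k)$, where $\chi$ and $k$ are evaluated at $\gamma^2/(1+S)$.

The function $\chi+4k$ is increasing, and $(|\gamma|+|v|)^2\le(1+S)(\gamma^2+m_*)$. So the first term is at most
$$v^2(\chi+4k)(\gamma^2+m_*)\le v^2(\chi+4k)(m_*)+2S\int_0^{\gamma^2+m_*}k(m)\,dm .$$
The second term is at most
$$C|v\gamma|\,k(\gamma^2)(1+S)^\kappa\log(1+S)\le CS\sqrt{m_*}\,|\gamma|\,k(\gamma^2).$$
As $|mk'|\le\kappa k$, both this expression and the integral term are at most $CS\{m_*k(m_*)+\gamma^2k(\gamma^2)\}$. Choose $C_1$ larger than this $C$. ∎

**Lemma 2.** *If $r=1+\rho$, then*
$$\frac d{dt}[\sigma]\le-[\rho\sigma]-[\sigma\tau]+C\kappa[\sigma].\tag{4}$$
*For bounded deterministic $\varphi$, the quantity $\mathcal E=\langle\int\chi_{xy}|\varphi(x)-\varphi(y)|^2\nu_x(dy)\rangle$ satisfies*
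$$\mathcal E(t)\le e^{C\kappa t}\mathcal E(0).\tag{5}$$

*Proof.* Let $\zeta\ge0$ be a symmetric weight. By Lemma 1, the derivative of $\langle\int\zeta\chi\,d\nu\rangle$ is at most the $\langle\cdot\rangle$-average over $z$ of
$$r_z\Big\{(1+C\kappa)\iint\zeta_{xy}\min(\chi_{zx},\chi_{zy})\,\nu_z(dx)\nu_z(dy)-2\int\zeta\chi\,d\nu_z\Big\}-\int\zeta\chi\theta\,d\nu_z .$$
For (4), take $\zeta=1$ and use
$$(\chi_1-\chi_2)_++\chi_1\theta_1\ge\chi_1\theta_2.\tag{6}$$
For (5), expand $|(\varphi(x)-\varphi(z))-(\varphi(y)-\varphi(z))|^2$. The cross term is nonpositive because $\min(\cdot,\cdot)$ is a positive semidefinite kernel. So the double integral is at most $2\int\zeta\chi\,d\nu_z$. ∎

## 4. Geometry of the Fermi ball

In Sections 4–6, $A$ is the ball of radius $d$, which loses no generality by scaling.

**Lemma 3.** *Let $d$ be large. At $t=0$, in the limit $L\to\infty$:*

1. *a ball of radius $\ell$ has $dx$-measure at most $(e\ell)^d$;*
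2. *$M(0,y)\le|y|^{-d}$ for all $y$;*
3. *$M(0,y)\le e^{-c_0d}$ for $|y|\ge1/10$.*

*Proof.* The measure of the ball is $(d\ell/2)^d/((d/2)!)^2$, which gives (1). With $z=d|y|$,
$$c(0,y)=(d/2)!\,(2/z)^{d/2}J_{d/2}(z).$$
Since $|J_{d/2}|\le1$, Stirling's formula gives $M(0,y)\le Cd\,(e|y|)^{-d}$. This proves (2), and also (3) for $|y|\ge1/2$.

For $|y|\le1/2$ use the product $c(0,y)=\prod_i(1-z^2/j_i^2)$ over the positive zeros of $J_{d/2}$. These satisfy $j_i>d/2$ and $\sum j_i^{-2}=1/(2d+4)$. Hence $0<c(0,y)\le e^{-z^2/(2d+4)}$. ∎

Put $\zeta_R(x,y)=\min(1,|x-y|^2/R^2)$ and $D_R(x)=\int\zeta_R\,d\nu_x$. The next lemma says that edges of length $\ell$ force edges at every larger scale. It is in the spirit of the Balian–Low theorem.

**Lemma 4.** *Let $\ell\le R$. At any time, and for any random set $S$,*
$$[D_R]\le \frac{Cd\,e^t}R,\qquad [1_SD_\ell]^2\le Cd^2\,\frac{e^tR}{\ell^2}\,[1_SD_R].$$

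*Proof.* Let $Q_R$ be the set of $q\in(2\pi/L)\mathbb Z^d$ that lie on a coordinate axis and satisfy $|q|\le1/R$. For $q\in Q_R$ we have $|e_q(x)-e_q(y)|^2\le4\zeta_R$. The average of the left side over $Q_R$ is at least $\zeta_R/(Cd)$.

Let $P$ be the projection of $L^2(dx)$ onto $\sqrt\omega\,V_t$, and put $B_q=e_qP-Pe_q$. Then $\|B_q\|\le1$ and
$$\|1_SB_q\|_{HS}^2=\int_S\pi(dx)\int|e_q(x)-e_q(y)|^2\,\nu_x(dy).$$
If $f\in V_t$ and $e_qf\in\mathcal H$, then $e_qf\in V_t$. Applying this to $\pm q$ gives
$$\operatorname{rank}B_q\le2|\Lambda\setminus(\Lambda-q)|\le2n|q|.$$
The last bound follows by counting lattice rows, since the volume of $A$ is at least twice that of its central section. This proves the first claim.

Any $q'\in Q_\ell$ is a sum of at most $3R/\ell$ elements of $Q_R$, and $B_{q+q''}=e_qB_{q''}+B_qe_{q''}$. With $\|\cdot\|_1$ the trace norm,
$$\|1_SB_{q'}\|_{HS}^2\le\|1_SB_{q'}\|_1\le\frac{3R}\ell\max_{q\in Q_R}\|1_SB_q\|_1\le\frac{3R}\ell\sqrt{\frac{2n}R}\Big(4\int_SD_R\,d\pi\Big)^{1/2}.$$
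Average over $q'$, take expectations and apply Jensen's inequality. ∎

## 5. The choice of rates and the proof of Theorem 1

Fix $\varepsilon=10^{-6}$, then a sufficiently small $\kappa$, and then take $d$ sufficiently large. For $j\ge0$ set
$$t_j=200^j\sqrt d,\qquad R_j=e^{(1-200\varepsilon)t_j},\qquad \ell_j=R_je^{-\varepsilon t_j},\qquad T_j=\kappa d\log R_j .$$
Also set $t_{-1}=0$ and $\ell_{-1}=1/10$. Let $\chi_j,\theta_j,\sigma_j,\tau_j$ correspond to the threshold $T_j$.

We reveal sharp locations faster:
$$r=1+\rho,\qquad \rho=\max_{j\ge0:\ t_j\le t}\sigma_j,$$
with $\rho=0$ before $t_0$. This rule is translation equivariant. Between jumps it gives a locally Lipschitz differential equation for $(\log\omega,\log N)$ in $L^\infty$. There are at most $n$ jumps, so the process is well defined.

By (4) and $\sigma_j+\tau_j=1$,
$$[\sigma_j](t)\le e^{-(t-t_j)/2}\,[\sigma_j](t_j)\le e^{-(t-t_j)/2}\qquad(t\ge t_j).\tag{7}$$

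**Lemma 5.** *For $R\ge R_j$ and $s>0$,*
$$\Big[\int\chi_j\zeta_R\,d\nu\Big]\le Cd^2e^{(1+C\kappa)t}\frac{R_j}{R^2},\tag{8}$$
$$\Big[\int_{|x-y|\le\ell_j}\theta_j\,d\nu\Big]\le e^{Ct}\big(3e^{-\varepsilon t_j}\big)^{\kappa d},\qquad \Big[\int_{M>s}\theta_j\,d\nu\Big]\le e^{Ct-T_j}s^{-\kappa}.\tag{9}$$
*Moreover, if $u=t_j$, $s=e^{-1000u}$ and $t_{j-1}\le t\le t_j$, then*
$$[\nu_x(M>s)]\le Ce^{-1000\varepsilon u}.\tag{10}$$

*Proof.* At time $0$, in the limit $L\to\infty$, Lemma 3 gives $\chi_j\le\min(1,(R_j/|x-y|)^{\kappa d})$. Hence $\chi_j\zeta_R\le(R_j/R)^2\zeta_{R_j}$. Now (8) follows from Lemma 4 and from (5), averaged over $\varphi=e_q$ with $q\in Q_R$.

For (9), use $\theta_j\le e^{t-T_j}(w_xw_y/M)^\kappa$, Hölder's inequality and (3). For the first bound, also use
$$\int_{|x-y|\le\ell}M^{-1}\,d\nu_x\le e^{2t}(3\ell)^d .$$

For (10), note that by (3) both ends of an edge have $w\le e^{Cu}$, except on a set of mass $e^{-u}$. If $j\ge2$, any remaining edge with $M>s$ has $\chi_{j-2}\ge1/2$, because $d$ is large. By (7), $[\sigma_{j-2}]\le e^{-u/500}$.

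If $j\le1$, use the threshold $T=d^{3/4}$ instead. Its sharp fraction is initially at most $e^{-c_0\kappa d}$ by Lemma 3. By (4) its mass grows by at most a factor $e^{C\kappa t}$. ∎

So the rule keeps correlations weak. The main work is to show that it departs very little from the uniform rate $1$.

**Proposition 6.** *For all $j\ge0$, $[\sigma_j](t_j)\le Ce^{-c_0t_j}$.*

*Proof of Theorem 1.* By (7), (10) and Proposition 6, uniformly in the time horizon,
$$\int\Big([\rho]+\Big[\int M\,d\nu\Big]\Big)dt\le Ce^{-c_0\sqrt d}.$$
Let $G(\lambda)=\lambda/(1+\lambda)$. Then $G(\lambda)\le\lambda$ and $\operatorname{Rem}_G(\lambda(1-a^2),\lambda)\ge-\lambda a^4$. Therefore
$$\frac d{dt}\,\frac1n\,\mathbb E\int e^t\omega\,G(\lambda)\,dx\ge-[\rho]-2\Big[\int M\,d\nu\Big].$$
Since $e^t\omega\le1$, translation invariance gives $\mathbb EG(\lambda_0)\ge\frac12-Ce^{-c_0\sqrt d}$. We also have $\mathbb E\lambda_0=1$ and
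$$\frac{1+\lambda}4-G(\lambda)=\frac{(\lambda-1)^2}{4(1+\lambda)}.$$
By Cauchy–Schwarz, $\mathbb E|\lambda_0-1|\le Ce^{-c_0\sqrt d}$. Thus the histories under $\mu$ and $\mu^0$ are close in total variation.

Fix a bounded window $B$. Under $\mu$, it contains a hidden particle at time $t$ with probability at most $e^{-t}|B|$. Under $\mu^0$ the conditional intensity of hidden particles is at most $\pi$, so that probability is at most $e^{-t}|B|+\mathbb E|\lambda_0-1|$.

Let $L\to\infty$, then $t\to\infty$, and then $B\uparrow\mathbb R^d$. This proves the total variation bound. For large $d$ the two measures are therefore not singular, and Theorem 3 gives full tolerance. ∎

## 6. Proof of Proposition 6

Fix $j$, put $u=t_j$ and $s=e^{-1000u}$, and drop the index from $\chi,\theta,\sigma,\tau$. Powers of $d$ are absorbed in exponentials because $u\ge\sqrt d$. A field $f$ is *negligible* if $[|f|]\le Ce^{-\varepsilon u}$.

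We first find a small flat fraction almost everywhere. We then show that it grows at nearly unit exponential rate. While it is very small its relative fluctuations are not controlled, so we follow an average over neighbours. Once it is larger, we follow $\tau$ itself.

### Step 1. A small flat fraction

Let $t^-=t_{j-1}+\varepsilon u$ if $j\ge1$, and $t^-=0$ if $j=0$. Let $\ell=\ell_{j-1}$, so that $e^{t^-}/\ell\le e^{3\varepsilon u}$.

At time $t^-$, the set $\{D_\ell<1/2\}$ has mass at most $Ce^{-\varepsilon u/2}$. This follows from (7) and (9) with index $j-1$, or from Lemma 3 when $j=0$.

Apply Lemma 4 at that time with
$$R=R_je^{9\varepsilon u},\qquad S=\{D_\ell\ge1/2,\ \tau<e^{t^-}R_j/R^2\}.$$
Since $D_R\le\tau+\int\chi\zeta_R\,d\nu$, (8) gives
$$[1_S]^2\le Cd^4e^{C\kappa u}\,(e^{t^-}/\ell)^2\,R_j/R\le e^{-2\varepsilon u}.$$
Define the level
$$h(t)=e^{-19\varepsilon u}\,\frac{e^{t^-}}{R_j}\,e^{(1-\varepsilon)(t-t^-)} .$$
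We have shown that
$$\tau\ge e^{\varepsilon u}h\quad\text{at time }t^-,\text{ outside a set of mass }Ce^{-\varepsilon u/2}.\tag{11}$$

Let $t^+$ be the time at which $h=e^{-50\varepsilon u}$. For $t^-\le t\le u$ we have $h\ge e^{-20\varepsilon u}e^t/R_j$, so $t^-+1<t^+\le\log R_j$. By Lemma 4 and (9), on $[t^-,t^+]$,
$$[\tau]\le e^{22\varepsilon u}h,\qquad e^{-2u}\le h\le e^{-50\varepsilon u}.\tag{12}$$

### Step 2. The dynamics of $\tau$

Put $g_{xy}(v)=v^2\theta(v^2/(w_xw_y))$. With $\theta$ evaluated at the same argument,
$$|g'|\le2|v|\theta,\qquad 2(1-4\kappa)\theta\le g''\le2\theta.\tag{13}$$
For fixed $x,z$ define
$$\phi(v)=\int g_{xy}(c-vb)\,\pi(dy),\qquad \xi=\xi(x,z)=-\phi'(0).$$
Then $\phi(0)=\tau(x)$, $0\le\phi''\le2$ and $|\xi|\le2$. Since $c$ is a projection kernel, $\int\xi^2\,\pi(dz)\le4$.

Because $N$ only increases, $(1-a^2)\tau^z\ge\phi(a)$. Write $(1-a^2)\tau^z=\tau-a\xi+\Delta_z$ and choose the lower values
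$$\check\tau^z=\begin{cases}\dfrac{\tau-a\xi+\min(\Delta_z,a^2)}{1-a^2},&a^2\le s,\\[2mm] \phi(a),&a^2>s.\end{cases}$$
They satisfy
$$0\le\check\tau^z\le\tau^z,\qquad |\check\tau^z-\tau|\le C(|a\xi|+a^2).\tag{14}$$

Differentiating $\lambda\tau$ between jumps gives $\mathcal D\tau=\int I_z\,\pi(dz)$, where
$$I_z=r_z\big\{(1-a^2)\check\tau^z-\tau+a\xi+\Delta_z'-a^2\theta_{xz}\big\}+a^2\theta_{xz}\chi_{xz}.$$
Here $\Delta'_z\ge0$ is the contribution of $\dot N$. The compensated jump of $\Gamma^2$ is $v_z^2$, so Lemma 1 gives
$$\Delta_z+\Delta'_z\ge(1-C\kappa)\,a^2\int\max(\theta_{xz},\theta_{zy})\,\nu_z(dy).$$
The right side is at most $a^2$, so the bound persists with $\min(\Delta_z,a^2)$ in place of $\Delta_z$. Using (6) when $a^2\le s$, and the convexity of $\phi$ otherwise,
$$I_z\ge\begin{cases}a^2\{(1-C\kappa)\chi_{xz}\tau(z)-C\kappa\theta_{xz}\},&a^2\le s,\\ -4a^2,&a^2>s.\end{cases}\tag{15}$$

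### Step 3. A power of $\tau$

Steps 3–5 take place on $[t^-,t^+]$. Put
$$p=\tfrac12+2\kappa,\qquad h_0=e^{-4u},\qquad f(\tau)=\Big(\frac{\tau+h_0}h\Big)^p,\qquad Y=f(\tau),$$
$$\widetilde M\psi(x)=\int_{M\le s}\chi_{xz}\,\psi(z)\,\nu_x(dz),\qquad W=f(\widetilde M\tau).$$
On $[0,1]$, the functions $f,f',|f''|$ are at most $e^{8u}$. By (12), $[Y^2]$ and $[W^2]$ are at most $e^{23\varepsilon u}$.

Together with (3), (10) and Hölder's inequality, this gives a rule that we use repeatedly:

> **(H)** The integral of $Y$ or $W$, at either endpoint, over the edges with $M>s$ is negligible. This remains true with an extra factor $(e^{2t}w_x)^\kappa$.

By (12), $[\tau Y]\le Ce^{22\varepsilon u}h^{1-p}$, so $\tau Y$ is negligible. Hence $MY-\widetilde MY$ is negligible as well.

We claim that, up to a negligible error,
$$\mathcal DY\ge(1-C\kappa)W-(1-\varepsilon/2+C\kappa)Y,\tag{16}$$
where the lower values are $\check Y^z=f(\check\tau^z)$.

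*Points $z$ with $a^2>s$.* By (13) and Cauchy–Schwarz, $(1-p)\phi'^2\le\phi\phi''$. Hence $f\circ\phi$ is convex, which is the reason for the choice of $p$.

For $|v|\le2$ we have $g_{xy}(c-vb)\le C(g_{xy}(c)+g_{xy}(b))$. Also $g_{xy}\le\max(1,w_x/w_z)^\kappa g_{zy}$. Therefore
$$0\le f(\phi(v))\le\bar Y:=C(e^{2t}w_x)^\kappa\,(Y(x)+Y(z)).$$
Convexity now gives $|(f\circ\phi)'|\le\bar Y$ on $[-1,1]$. In particular,
$$|\check Y^z-Y|\le|a|\,\bar Y.\tag{17}$$
The contribution of $z$ to $\mathcal DY$ is at least
$$r_z\big\{(1-a^2)(f(\phi(a))-f(\tau))+f'(\tau)(a\xi-a^2\tau-a^2\theta_{xz})\big\}\ge-Ca^2(\bar Y+e^{8u}\theta_{xz}),$$
again by convexity. Its integral is negligible by (H) and (9).

*Points $z$ with $a^2\le s$.* By (14), $\int_{a^2\le s}(\check\tau^z-\tau)^2\,\pi(dz)\le Cs$, so the Taylor remainders are negligible. By (15), these points contribute at least $(1-C\kappa)f'(\tau)\widetilde M\tau-C\kappa Y$. Concavity of $f$ gives
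$$f'(\tau)\widetilde M\tau\ge W-(1-p)Y-(h_0/h)^p .$$
Finally, the motion of $h$ contributes $-p(1-\varepsilon)Y$. This proves (16).

Write $\delta_z(y)=\check Y^z(y)-Y(y)$. Using (17) and (H) for $b^2>s$, and (14) for $b^2\le s$, we also obtain:
$$\text{the field } y\mapsto\int|b|\,|\delta_z(y)|\,\pi(dz)\text{ is negligible.}\tag{18}$$

### Step 4. Averaging over neighbours

Choose an even $C^2$ function $H$ with $H(v)=v^2$ for $v^2\le\sqrt s$ and
$$0\le H\le\min(v^2,C\sqrt s),\qquad |H'|\le C|v|,\qquad |H''|\le C.$$
Put
$$E=\frac{H(\Gamma(x,y))}{\lambda_x\lambda_y},\qquad E^z=\frac{H(\Gamma(x,y)-v_z(x,y))}{\lambda_x\lambda_y},\qquad Z(x)=\int E\,Y(y)\,\pi(dy).$$
Then $E\le M$, with equality when $M\le s$. So $Z\le MY$, and the fields $Z$, $MY$, $\widetilde MY$ differ by negligible amounts.

Define lower values by $(1-a^2)\check Z^z=\int E^z\check Y^z\,d\pi$. The product rule gives
$$\mathcal DZ=\int E\,(\mathcal DY-rY)\,d\pi+\iint\Big\{\frac{\operatorname{Rem}_H(\Gamma-v_z,\Gamma)}{\lambda_x\lambda_y}\,Y(y)+\big(E^z-(1-b^2)E\big)\delta_z(y)\Big\}\,\pi(dy)\,r_z\pi(dz).$$

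We have $|E^z-E|+b^2E\le C(|abc|+a^2b^2+b^2c^2)$, whose $\pi(dx)$-integral is at most $C|b|$. So the last term is negligible by (18).

The normalized remainder of $H$ is always $O(a^2b^2)$. It equals $a^2b^2$ unless $a^2>s$, $b^2>s$ or $c^2>s^{3/4}$. Under the weight $a^2b^2$, these exceptional triples have mass at most $2[\nu(M>s)]+s^{1/4}$, because $\pi\{y:c^2>s^{3/4}\}\le s^{-3/4}$. By Cauchy–Schwarz, the remainder term is therefore at least $M(MY)$, up to a negligible error.

Put $U=W-\widetilde MY$, which is nonnegative by Jensen's inequality, and let $\varepsilon_1=\varepsilon/3$. By (16) and (H), up to a negligible error,
$$\mathcal DZ\ge(2-C\kappa)(MZ-Z)+\tfrac12MU+\varepsilon_1Z-\widetilde M(\rho Y).$$
Hölder's inequality gives
$$\widetilde M(\rho Y)\le\min\big\{\widetilde MY,\ (M\rho)^{1/3}(\widetilde MY+U)\big\}.$$
Distinguish the cases $M\rho\ge\varepsilon_1^3$ and $M\rho<\varepsilon_1^3$. Up to a negligible error,
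$$\mathcal DZ\ge(2-C\kappa)(MZ-Z)+\tfrac12MU-\min(Z,\varepsilon_1U)-\varepsilon_1^{-3}Z\,M\rho.\tag{19}$$

Next we bound the fluctuations of $Z$. Write $(1-a^2)(\check Z^z-Z)=X_1+X_2+X_3$, where
$$X_1=\int(E^z-(1-a^2)E)\,Y\,d\pi,\qquad X_2=\int E\,\delta_z\,d\pi,\qquad X_3=\int(E^z-E)\,\delta_z\,d\pi .$$
We claim that
$$\int\min(|X_i|,X_i^2)\,\pi(dz)\ \text{ is negligible for }i=1,2,3.\tag{20}$$

*The term $X_3$.* This follows from (18), as above.

*The term $X_1$.* Taylor's formula gives $X_1=-a\xi_1+O(a^2)(MY(x)+MY(z))$. By the projection property, $\int\xi_1^2\,\pi(dz)\le C\,M(Y^2)(x)$. On $\{a^2\le s\}$, the integral of $X_1^2$ is at most $Cse^{16u}$. On $\{a^2>s\}$, the integral of $|X_1|$ is negligible by Cauchy–Schwarz and (10).

*The term $X_2$.* Edges with $\min(\lambda_x,\lambda_y)\le s^{1/8}$ have mass at most $2e^us^{1/8}$. By (14), $\int|\delta_z(y)|\,\pi(dz)\le Ce^{8u}$, so their contribution is negligible.

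On all other edges, $E\le\min(M,Cs^{1/4})$. Their contribution $X_2'$ satisfies
$$\int X_2'^2\,\pi(dx)\le Cs^{1/4}\Big(\int|\delta_z|\,d\pi\Big)^2\le Cs^{1/4}e^{16u}\Big(1+\int\xi(y,z)^2\,\pi(dy)\Big).$$
Integrating over $z$ completes the proof of (20).

### Step 5. A minimum principle for $Z$

Let $\beta=\varepsilon^4$, $F=(1+Z)^{-\beta}$ and $\psi=\beta(1+Z)^{-1-\beta}$. We have $\operatorname{Rem}_F(Z+X,Z)\le C\min(|X|,X^2)$. So the remainder in (2) is negligible by (20), together with (10) for the points with $a^2>1/2$.

Put $\mathcal I=[\psi\,(MZ-Z)]$. By symmetry, $\mathcal I$ is the integral of $(\psi_x-\psi_y)(Z_y-Z_x)$ over the edges with $Z_y>Z_x$, so $\mathcal I\ge0$. From (2) and (19),
$$\frac d{dt}[F]\le-[\rho F]-\mathcal I-\tfrac12[\psi\,MU]+[\psi\min(Z,\varepsilon_1U)]+\varepsilon_1^{-3}[\psi Z\,M\rho]+Ce^{-\varepsilon u}.$$

Call an edge *steep* if $1+Z_y\ge10(1+Z_x)$. On steep edges the integrand of $\mathcal I$ is at least $0.8\,\psi_x(1+Z_y)$. We absorb the two positive terms edge by edge.

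- The quantity $\psi_x\min(Z_x,\varepsilon_1U_x)$ is at most $0.1\,\psi_x(1+Z_y)$ on steep edges. On other edges $\psi_x\le100\psi_y$, so it is at most $\frac12\psi_yU_x$.
- The quantity $\varepsilon_1^{-3}\psi_xZ_x\rho_y$ is at most $0.1\,\psi_x(1+Z_y)$ if $1+Z_y\ge10\varepsilon_1^{-3}(1+Z_x)$. Otherwise $F_x\le2F_y$, so it is at most $2\beta\varepsilon_1^{-3}\rho_yF_y\le\rho_yF_y$.

Hence $\frac d{dt}[F]\le Ce^{-\varepsilon u}$.

By (10) and (11), at time $t^-$ we have $Z\ge\frac12e^{\varepsilon u/2}$ outside a set of mass $Ce^{-\varepsilon u/2}$. So $[F]\le Ce^{-c_0u}$ throughout $[t^-,t^+]$. If $Z\ge1$, then $M\tau+h_0\ge h$ by Jensen's inequality. Thus at each time in $[t^-,t^+]$,
$$M\tau\ge h/2\quad\text{outside a set of mass }Ce^{-c_0u}.\tag{21}$$

### Step 6. From a small flat fraction to a full one

Apply (2) to $F=(1-\tau/\eta)_+^2$, where $\eta=\eta(t)\ge e^{-51\varepsilon u}$. Put $\psi=-\partial_\tau F$. By (10), (14) and (15), for $t^-\le t\le u$,
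$$\frac d{dt}[F]\le-(1-C\kappa)\Big[\psi\int\chi_{xz}\tau(z)\,\nu_x(dz)\Big]+\Big(C\kappa+\frac{\dot\eta}\eta\Big)[\psi\tau]+Ce^{-\varepsilon u}.\tag{22}$$

First take $\eta=2e^{-51\varepsilon u}$ on $[t^+-1,t^+]$. The inner integral is at least $M\tau-\tau$, and $\psi\tau\le1$. So $[\psi\,M\tau]\le C$ at some time $t^*$ in this interval. On $\{\tau\le\eta/2\}$ we have $\psi\ge1/\eta$. By (21), the set $\{\tau\le e^{-51\varepsilon u}\}$ therefore has mass at most $Ce^{-c_0u}$ at time $t^*$.

Now restart at $t^*$ with $\eta(t)=\min\{\frac14,\,e^{-51\varepsilon u+(t-t^*)/2}\}$. Put $\tilde\tau=\min(\tau,\eta)$. The inner integral in (22) is at least $M\tilde\tau-\eta\tau$. Since $\psi$ is a decreasing function of $\tilde\tau$, reversibility gives $[\psi\,M\tilde\tau]\ge[\psi\tau]$. Hence $\frac d{dt}[F]\le Ce^{-\varepsilon u}$, and $[F]\le Ce^{-c_0u}$ up to time $u$.

As $t^*\le(1-200\varepsilon)u$, we have $\eta=1/4$ on $[(1-\varepsilon)u,u]$. On that interval $\{\tau<1/8\}$ has mass at most $4[F]$, so (4) gives
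$$\frac d{dt}[\sigma]\le-\tfrac1{10}[\sigma]+Ce^{-c_0u}.$$
Therefore $[\sigma](u)\le Ce^{-c_0u}$. ∎

## 7. Proof of Theorem 3

Write $\mu=\mu_A$.

**All one-point Palm measures are equivalent.** Approximate $\mu$ on tori, using uniformly bounded frequency sets whose rescaled counting measures converge weakly to $1_A$.

For a configuration $\mathcal X$ drawn from the torus version of $\mu^0$, put $g(y)=\Psi(y,\mathcal X)/\Psi(0,\mathcal X)$. For real $y$, $|g(y)|^2$ is the ratio of the densities of $\mu^y$ and $\mu^0$. The function $g$ is entire and $g(0)=1$. Expanding $\Psi$ along its first row gives $\mathbb E|g(y)|^2\le e^{C_A|y|}$ for $y\in\mathbb C^d$.

By Montel's theorem these laws are tight. A subsequential limit $g$ is almost surely a nonzero entire function. So for almost every real $y$, we have $g(y)\ne0$ almost surely. For local events $\mathcal B$, and hence for all events,
$$\mu^0(\mathcal B)\le\mathbb P(|g(y)|\le\eta)+\eta^{-2}\mu^y(\mathcal B)\qquad(\eta>0).$$
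Thus $\mu^0\ll\mu^y$ for almost every $y$. The set of such $y$ is closed under addition, so it is all of $\mathbb R^d$.

Assume from now on that $\mu^0$ and $\mu$ are not singular.

**We have $\mu\ll\mu^0$.** The part of $\mu$ singular to $\mu^0$ is translation invariant, by the first step. By ergodicity it is a multiple of $\mu$, so it is zero.

**We have $\mu^0\ll\mu$.** The part of $\mu^0$ singular to $\mu$ is quasi-invariant under translations. Take a $\mu$-null set carrying it, and let $\mathcal G$ be the set of configurations almost all of whose translates lie in that set. Then $\mathcal G$ is invariant and $\mu$-null, and it carries the singular part. Consider the invariant event
$$\Omega_0=\{\mathcal X:\ \mathcal X\setminus\{x\}\notin\mathcal G\text{ for every }x\in\mathcal X\}.$$

By Campbell's formula and the first step, adding an independent uniform point $y\in[0,1]^d$ to a sample of any $\mu^x$ gives a law absolutely continuous with respect to $\mu$.

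Let $\mathcal X\sim\mu$ and $\mathcal X'=\mathcal X\cup\{y\}$. Since $\mu\ll\mu^0$, the law of $\mathcal X'$ is absolutely continuous with respect to $\mu$. Almost surely $\mathcal X'\setminus\{y\}\notin\mathcal G$. By Campbell's formula, almost surely $\mathcal X'\setminus\{x\}\notin\mathcal G$ for all $x\in\mathcal X$ as well.

Hence $\mu(\Omega_0)>0$, and $\mu(\Omega_0)=1$ by ergodicity. Campbell's formula now gives $\mu^0(\mathcal G)=0$.

Finally, equivalent point processes have equivalent Palm measures at almost every point. Induction on $k$ gives full tolerance. ∎

## 8. Proof of Theorem 2

For a bounded set $B$, let $\mathcal V_B(f)$ be the second moment under $\mu_f$ of the likelihood ratio of $\mu_f^0$ to $\mu_f$, both restricted to $B$. Put $\mathcal V=\sup_B\mathcal V_B$. Equivalently,
$$\mathcal V(f)=\sup_\varphi\{2\mu_f^0(\varphi)-\mu_f(\varphi^2)\}$$
over bounded local functions $\varphi$. So $\mathcal V$ is lower semicontinuous, and $\mathcal V(f)<\infty$ implies $\mu^0_f\ll\mu_f$.

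**A locality estimate.** Let $f=(1-e^{-t})1_A$, where $A$ is a symmetric finite union of closed cubes. Then $\mu_f$ is the law of the set revealed by time $t$ at rate $1$. Its likelihood ratios are bounded by $e^t$.

On the torus, first reveal for time $t$ inside the ball $B$ of radius $R$, and then for time $t$ outside it. The final state has the same law as under uniform revelation. In the second phase, (1) gives
$$\frac d{dt}\,\mathbb E\lambda_0^2\le\int_{B^c}\mathbb E\,\frac{\Gamma(0,z)^4}{\lambda_z}\,dz .$$
The function $(\Gamma,\lambda)\mapsto\Gamma^4/\lambda$ is convex and $\Gamma$ is a martingale. So the right side is bounded by its final value, which is at most $e^{3t}\langle\int_{|x-y|>R}M\,d\nu\rangle$, computed for uniform revelation.

Take $T=0$. On edges with $w_x,w_y\le1/\eta$ we have $M\le\eta+C_{\eta,t}\chi$. Apply (3), (5) averaged over $Q_R$, and Jensen's inequality. Letting $L\to\infty$,
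$$\mathcal V(f)\le\mathcal V_B(f)+C_t\,\eta+C_{\eta,t,d}\Big(\int K_f(y)^4\,\zeta_R(0,y)\,\varrho_f\,dy\Big)^\kappa.\tag{23}$$
Here $\varrho_f$ is the intensity, $dy$ is Lebesgue measure, and $K_f$ is the kernel normalized by $K_f(0)=1$. The constants do not depend on $A$.

**The construction.** Start with a symmetric cube $A_1$. Given $A_j$, put $f_j=(1-e^{-j})1_{A_j}$. Divide $A_j$ into small cubes, and keep each symmetric pair independently with probability $(1-e^{-j})/(1-e^{-j-1})$. Call the result $A'$, and put $f'=(1-e^{-j-1})1_{A'}$.

The function $g=f'-f_j$ is bounded and centred, and its values on different pairs of cubes are independent. Hence $\mathbb E\|g*g\|_2^2\to0$ as the mesh tends to zero. By Plancherel's theorem, along a suitable sequence of choices the kernels of $f'$ converge to that of $f_j$ in $L^4$. Being uniformly Lipschitz, they also converge uniformly.

Since the likelihood ratios are bounded, $\mathcal V_B(f')\to\mathcal V_B(f_j)$. Apply (23) to $f'$. Let the mesh tend to zero, then $R\to\infty$, and then $\eta\to0$. This gives $\limsup\mathcal V(f')\le\mathcal V(f_j)$.

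We can therefore choose $A_{j+1}\subset A_j$ with
$$\mathcal V(f_{j+1})\le\mathcal V(f_j)+2^{-j},\qquad \int f_{j+1}\ge(1-2^{-j})\int f_j .$$
The compact set $A=\bigcap_jA_j$ has positive measure, and $f_j\to1_A$ in $L^1$. By lower semicontinuity $\mathcal V(1_A)<\infty$. Hence $\mu_A^0\ll\mu_A$, and Theorem 3 completes the proof. ∎
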